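# BOUNDARY DUALITY FOR INTEGRAL CURRENTS AND THE LEAST AREA BOUNDED BY MULTIPLES OF A CYCLE

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

The Hahn–Banach Theorem expresses the least mass of a real current with given boundary in terms of differential forms. We show that in $\mathbf R^n$ the same expression gives the least mass of an *integral* current, up to a factor depending only on $n$. Consequently, the least area bounded by $k$ times a cycle is at least $c_nk$ times the least area bounded by the cycle. This answers a question raised by the examples of L. C. Young, Morgan and White. It makes uniform a theorem of R. Young, in which the constant depends on $k$. Applications to calibrations, cycles mod $k$ and flat norms are given.

**TABLE OF CONTENTS**

1. Introduction.
2. Real and Integral Fillings.
3. Localization of Integral Fillings.
4. Almost Minimizing Cycles.
5. The Local Estimate.
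6. Integral Boundary Duality.
7. Applications.

## 1. Introduction.

Lower bounds for area usually come from Stokes' Theorem. If $\Gamma=\partial T$ and $d\alpha$ has comass at most one, then $\mathbf M(T)\ge\Gamma(\alpha)$. Harvey and Lawson [HL, §4] showed that conditions of this type characterize the boundaries of positive currents on a calibrated manifold. Their method is to identify the polar of a closed convex set of boundaries and apply the Bipolar Theorem. The currents produced in this way have real multiplicities and may be diffuse.

This paper is concerned with what such duality says about integral currents. For an integral $(p-1)$-boundary $\Gamma$ in $\mathbf R^n$, set
$$F_{\mathbf Z}(\Gamma)=\inf\{\mathbf M(T):\ T\text{ integral},\ \partial T=\Gamma\},\qquad F_{\mathbf R}(\Gamma)=\sup\{\Gamma(\alpha):\ \text{comass}(d\alpha)\le1\}.$$
By Federer [F₂], $F_{\mathbf R}(\Gamma)$ is the least mass of a real filling and equals $\lim_k F_{\mathbf Z}(k\Gamma)/k$. The two quantities agree when $p=1$, $n-1$ or $n$.

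In the other dimensions they can differ. In 1963 L. C. Young [Y] found a curve in $\mathbf R^4$ with $F_{\mathbf Z}(2\Gamma)<2F_{\mathbf Z}(\Gamma)$. Morgan [M] and White [W] gave examples for higher multiples. This leads to the following.

**Question.** *Can the ratio $F_{\mathbf Z}(k\Gamma)/kF_{\mathbf Z}(\Gamma)$ be arbitrarily small in a fixed $\mathbf R^n$? Equivalently, is $F_{\mathbf Z}/F_{\mathbf R}$ unbounded?*

The strongest earlier result known to us treats each $k$ separately.

**THEOREM 1.1. (R. Young [Yo]).** *For each $n$ and $k$ there is a constant $C_{n,k}$ such that $F_{\mathbf Z}(\Gamma)\le C_{n,k}F_{\mathbf Z}(k\Gamma)$ for all integral boundaries $\Gamma$ in $\mathbf R^n$.*

(The versions for cellular cycles, Lipschitz cycles and integral currents are equivalent by the Deformation Theorem.) The Question asks whether one can take $C_{n,k}=C_n/k$. Our main result says that one can.

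**THEOREM 6.1. (Integral Boundary Duality).** *There is a constant $C_n$ with the following property. Let $\Gamma$ be an integral $(p-1)$-boundary in $\mathbf R^n$, and suppose that*
$$\Gamma(\alpha)\le\lambda\qquad\text{for all test forms }\alpha\text{ with }\operatorname{comass}(d\alpha)\le1 .$$
*Then $\Gamma$ bounds an integral current of mass at most $C_n\lambda$. That is,*
$$F_{\mathbf R}(\Gamma)\le F_{\mathbf Z}(\Gamma)\le C_nF_{\mathbf R}(\Gamma).$$

The argument has three parts.

**LOCALIZATION.**

In §2 a standard polar argument (cf. [HL]) is carried out on an arbitrary open set. It turns smallness of $\Gamma$ on the test forms in a ball into a small real filling in that ball. We call such a ball *light*. In §3 we show that integral fillings on light balls can be glued, even when the radii vary. The obstruction to gluing is an integer, and the real filling forces it to vanish.

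**ALMOST MINIMIZING CYCLES.**

The difference of a rational filling and an integral filling is a cycle with multiplicities in $\frac1k\mathbf Z$. In §4 we measure its distance from integrality by a concave energy. In §5 we prove that cycles which almost minimize this energy can be rounded locally, at a cost independent of $k$.

**PASSAGE THROUGH THE SCALES.**

In §6 a given cycle is replaced by almost minimizers at larger and larger scales. The cost of each step is bounded by the drop in energy, and so the costs telescope.

Two ideas are taken from [Yo]: decomposition by means of quasiminimizers, and deformation onto complexes of variable mesh. The proof there uses uniform rectifiability, which requires a lower density bound, and that bound degenerates as $k\to\infty$. Here it is replaced by an estimate which is quadratic in the density and improves itself under passage to smaller scales. Theorem 1.1 enters only qualitatively, to ensure that certain quantities are finite for each fixed $k$.

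*Note.* We use the standard theory of currents [F₁]. Currents on $\mathbf R^n$ have compact support, except for the one furnished by Lemma 2.2. A *chain* is a rectifiable current of finite mass with real multiplicities. It is an *integer chain* if these lie in $\mathbf Z$, and a *$k$-chain* if they lie in $\frac1k\mathbf Z$. A *$k$-cycle* is a $k$-chain without boundary. Balls are open unless stated otherwise, and $B_r=B(0,r)$. The letters $C,c$ denote positive constants depending only on $n$. Other dependence is indicated by a subscript. The cases $p=1$ and $p=n$ being classical, we assume $2\le p\le n-1$ in §§2–6.

## 2. Real and Integral Fillings.

Let $\mathcal B$ be the group of boundaries of integer $p$-chains. Its elements need not have finite mass. However, every integer chain is a limit in mass of integral currents.

**DEFINITION 2.1.** For $\Gamma\in\mathcal B$ and $U\subset\mathbf R^n$ open, set
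$$F_{\mathbf Z}(\Gamma,U)=\inf\{\|T\|(U):\ T\text{ an integer chain},\ \partial T=\Gamma\text{ on }U\},$$
$$F_{\mathbf R}(\Gamma,U)=\sup\{\Gamma(\alpha):\ \alpha\in\mathcal D^{p-1}(U),\ \text{comass}(d\alpha)\le1\}.$$
We omit $U$ when $U=\mathbf R^n$.

Both are subadditive in $\Gamma$ and increasing in $U$, and $F_{\mathbf R}\le F_{\mathbf Z}$. If the sets $U_i\subset U$ have overlap at most $C$, then
$$\sum_iF_{\mathbf Z}(\Gamma,U_i)\le CF_{\mathbf Z}(\Gamma,U).\tag{2.1}$$

**LEMMA 2.2. (The Duality Lemma).** *Let $\lambda>0$. Then $F_{\mathbf R}(\Gamma,U)\le\lambda$ if and only if there is a current $S$ on $U$ with $\partial S=\Gamma$ on $U$ and $\mathbf M(S)\le\lambda$.*

**Proof.** This is the argument of [HL, Theorem 4.3] without the positivity condition (cf. also [F₂]). The set $\{\partial S:\mathbf M(S)\le\lambda\}$ of currents on $U$ is convex, symmetric and weakly compact. Test it on $S=\lambda\delta_x\xi$, with $\xi$ a unit simple $p$-vector. This shows that its polar consists exactly of the forms $\alpha$ with $\text{comass}(d\alpha)\le1/\lambda$. Now apply the Bipolar Theorem. ∎

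We recall the radial projections of Federer and Fleming ([FF], [F₁, 4.2.2–4.2.9]). Let $K$ be a ball, or a simplex from a fixed finite list of shapes, of dimension $m$ and diameter $d$. For $a$ in the concentric copy of $K$ of half the size, let $\pi_a$ be radial projection from $a$ onto $\partial K$, extended by the identity outside $K$. On $K$ we have $|D\pi_a(x)|\le Cd/|x-a|$. For $q<m$, the $q$th power of this bound has mean value at most $C$ in $a$.

Let $T$ be a normal $q$-current with $q<m$. If $m<n$, suppose it lies in an $m$-dimensional complex having $K$ as a simplex. For almost every $a$, the image $\pi_{a\#}T$ and the linear homotopy $H_aT$ are defined, as limits in mass of their Lipschitz truncations. They satisfy
$$T=\pi_{a\#}T+\partial H_aT+H_a\partial T,$$
and the mean value in $a$ of
$$\mathbf M\big(\pi_{a\#}(T\llcorner\operatorname{int}K)\big)+d^{-1}\mathbf M(H_aT)$$
is at most $C\|T\|(\operatorname{int}K)$. Both operations preserve integral currents.

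In particular, if $\Gamma$ is an integral $(p-1)$-cycle, the current $H_a\Gamma$ shows that
$$F_{\mathbf Z}(\Gamma,B(x,r))\le Cr\,\|\Gamma\|(B(x,r)).\tag{2.2}$$

## 3. Localization of Integral Fillings.

By a *mesh function* we mean a 1-Lipschitz function $h$ on $\mathbf R^n$ which lies between two positive constants. Consider the maximal dyadic cubes $Q$ with $\operatorname{diam}Q\le\frac1{100}\min_Qh$. The sides of two touching cubes have ratio at most 2. Triangulate the undivided faces, in order of increasing dimension, by coning from their centers. The result is a triangulation of $\mathbf R^n$ with finitely many shapes, whose simplices have size comparable to $h$.

For each vertex $v$, let $O_v$ be its open star and set
$$B_v=B(v,h(v)/2).$$
Then $\overline{O_v}\subset B(v,h(v)/4)$, and the balls $B_v$ have overlap at most $C$.

**LEMMA 3.1.** *Suppose given finitely many normal currents of dimension at most $p$, together with their boundaries. To each vertex $v$ assign at most two subfamilies of them. Then there are linear operators $P,H$ on the span of these currents, preserving integrality, with the following properties.*

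(i) *$T=PT+\partial HT+H\partial T$ and $\partial PT=P\partial T$, and $PT$ lies in the $p$-skeleton.*

(ii) *If $T=0$ on $O_v$, then $PT=0$ and $HT=0$ on $O_v$.*

(iii) *For each subfamily $\mathcal T$ assigned to $v$,*
$$\sum_{T\in\mathcal T}\big(\|PT\|+h(v)^{-1}\|HT\|\big)(O_v)\le C\sum_{T\in\mathcal T}\|T\|(O_v).$$

**Proof.** Project radially in all simplices of dimension $n$, then $n-1$, and so on down to $p+1$. Let $P$ be the composite and $H$ the sum of the homotopies. A point can be moved into $O_v$ only from an open simplex having $v$ as a vertex, and so only from $O_v$. This gives (i) and (ii).

At most $2(n+1)$ subfamilies are assigned to the vertices of a given simplex. By Chebyshev's inequality its center can be chosen so that the mean value estimate of §2 holds, up to a factor $C$, for the current images of all these subfamilies. This gives (iii). ∎

**LEMMA 3.2.** *Let $\Gamma$ be an integral $(p-1)$-cycle. Include among the currents of Lemma 3.1 a cone over $\Gamma$ with vertex in $\operatorname{supp}\Gamma$. Then*
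$$P\Gamma=\partial T_0+\Gamma^\flat,$$
*where $T_0$ is an integral current in the $p$-skeleton and $\Gamma^\flat$ is the boundary of an integer simplicial chain. Moreover, suppose $S$ is one of the given currents and $\partial S=\Gamma$ on $O_v$. Then $PS-T_0$ is simplicial on $O_v$, and*
$$\|T_0\|(O_v)\le\|PS\|(O_v),\qquad\|\Gamma^\flat\|(O_v)\le Ch(v)^{-1}\|PS\|(O_v).\tag{3.1}$$

**Proof.** The image of the cone under $P$ is $\sum_\tau f_\tau[\tau]$, summed over the $p$-simplices, with $f_\tau$ an integer-valued BV function. Let $b_\tau$ be an integer median of $f_\tau$, and set
$$T_0=\sum(f_\tau-b_\tau)[\tau],\qquad\Gamma^\flat=\partial\sum b_\tau[\tau].$$
On $O_v$ we have $\partial(PS-T_0)=\Gamma^\flat$, which lies in the $(p-1)$-skeleton. By the Constancy Theorem, $PS-T_0$ has constant multiplicity on each $p$-simplex $\tau$ of $O_v$.

A median minimizes the $L^1$-distance to the constants, so $\|T_0\|(\tau)\le\|PS\|(\tau)$. Hence the simplicial chain $PS-T_0$ has mass at most $2\|PS\|(O_v)$ on $O_v$. The bound for its boundary follows. ∎

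**DEFINITION 3.3.** A ball $B$ of radius $r$ is **light** for $\Gamma$ if $F_{\mathbf R}(\Gamma,B)<c_*r^p$. The constant $c_*=c_*(n)>0$ is fixed in the next proof.

**THEOREM 3.4. (The Gluing Theorem).** *Let $\Gamma\in\mathcal B$, let $h$ be a mesh function, and let $U$ be open. Set*
$$\Sigma=\sum_{B_v\cap U\ne\emptyset}F_{\mathbf Z}(\Gamma,B_v).$$

(a) *If every $B_v$ meeting $U$ is light, then $F_{\mathbf Z}(\Gamma,U)\le C\Sigma$.*

(b) *Suppose $h\equiv2r$ and $\Gamma=\sum_j\partial S_j$ is a finite sum, where each $S_j$ is a chain with $\partial S_j\in\mathcal B$ and support of diameter at most $d$. Assume $d\ge r$. Then*
$$F_{\mathbf Z}(\Gamma,U)\le C\Sigma+C\frac dr\sum_j\mathbf M(S_j).$$

**Proof.** By approximating integer chains in mass, we may assume that $\Gamma$ and the $\partial S_j$ are integral cycles. Here we use (2.1) and the fact that lightness is a strict inequality.

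List the vertices $v_1,v_2,\dots$ whose stars meet $U$, and write $O_i=O_{v_i}$. Choose nearly optimal integer chains for $F_{\mathbf Z}(\Gamma,B_{v_i})$ and restrict them to suitable slightly smaller balls. We obtain integral currents $T_i$, all but finitely many zero, with
$$\partial T_i=\Gamma\ \text{ on }O_i,\qquad\sum_i\mathbf M(T_i)\le\Sigma',$$
where $\Sigma'>\Sigma$ is arbitrary. In Lemma 3.1 assign $\{T_i\}$ to $v_i$.

*Step 1. We find an integer chain $T_0$ with $\partial T_0=P\Gamma$ on $U$, whose mass in $U$ obeys the asserted bound with $\Sigma'$ in place of $\Sigma$.*

In case (a), the Duality Lemma gives a real filling of $\Gamma$ on $B_{v_i}$ of mass at most $c_*h(v_i)^p$. Take it to be zero if the ball misses $\operatorname{supp}\Gamma$. Restrict it to a slightly smaller ball so that it is normal, and assign it to $v_i$ as the second subfamily. By (3.1),
$$\|\Gamma^\flat\|(O_i)\le Cc_*h(v_i)^{p-1}.$$
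Since $\Gamma^\flat$ is simplicial with integer coefficients, it vanishes on $O_i$ once $c_*$ is small enough. We fix such a $c_*$. Then $\partial T_0=P\Gamma$ on $U$. Applying (3.1) with $S=T_i$ gives $\|T_0\|(U)\le C\Sigma'$.

In case (b), assign the whole family $\{S_j\}$ to every vertex. Lemma 3.2 gives $P\partial S_j=\partial T_{0,j}+\Gamma_j^\flat$ with
$$\mathbf M(T_{0,j})+r\,\mathbf M(\Gamma^\flat_j)\le C\,\mathbf M(PS_j).$$
The support of $\Gamma_j^\flat$ has diameter at most $Cd$. Let $T_0$ be the sum of the $T_{0,j}$ and of cones over the $\Gamma^\flat_j$. Its mass is at most $C(d/r)\sum\mathbf M(S_j)$.

*Step 2. We glue.* Let $\lambda_i$ be the barycentric coordinate of $v_i$. Put $g_i=\max_{l\le i}\lambda_l$ and $g_0=0$. For $0<t<1/(n+1)$ the sets
$$A_i=\{g_i>t\}\setminus\{g_{i-1}>t\}$$
are disjoint and cover $U$, and $\overline{A_i}\subset O_i$. The current
$$Z_i=\partial(HT_i\llcorner A_i)-(\partial HT_i)\llcorner A_i$$
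is supported in $O_i$, and it is the difference of the slices of $HT_i$ by $g_i$ and $g_{i-1}$. These functions have gradient at most $C/h(v_i)$ on $O_i$. So by Lemma 3.1(iii) we can choose $t$ so that the $Z_i$ are integer chains and $\sum\mathbf M(Z_i)\le C\Sigma'$.

Now set
$$T=T_0+H\Gamma+\sum_i\partial(HT_i\llcorner A_i).$$
On $U$ we have $\partial T=P\Gamma+\partial H\Gamma=\Gamma$. On $O_i$ we have $H\Gamma+\partial HT_i=T_i-PT_i$. Therefore
$$T=T_0+\sum_i(T_i-PT_i)\llcorner A_i+\sum_iZ_i\qquad\text{on }U,$$
and $\|T\|(U)\le\|T_0\|(U)+C\Sigma'$. ∎

The freedom to vary the mesh is used in the next result.

**LEMMA 3.5. (The Stopping Lemma).** *Let $\Gamma\in\mathcal B$, and let $\nu$ be a measure with $\nu(\mathbf R^n)\le100^{-p}$. Suppose that whenever $B(z,2r)\subset B_2$ and $\nu(B(z,2r))\le r^p$, the ball $B(z,r)$ is light and*
$$F_{\mathbf Z}(\Gamma,B(z,r))\le\Lambda r^p.$$
*Then $F_{\mathbf Z}(\Gamma,B_1)\le C\Lambda\,\nu(\mathbf R^n)$.*

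**Proof.** Call $B(y,s)$ *dense* if $\nu(B(y,s))>(s/2)^p$. Dense balls have radius less than $1/50$. For small $\sigma>0$ define a mesh function by
$$h(x)=\max\big\{\sigma,\ \sup\{2s-|x-y|:\ B(y,s)\text{ is dense}\}\big\}.$$
No ball $B(x,h(x))$ is dense. Hence every $B_v$ meeting $B_1$ is light, and Theorem 3.4(a) applies. It remains to estimate $\Sigma$.

Call $B(y,s)$ *critical* if it is dense and $B(y,14s)$ is not. Every dense ball lies in a concentric critical ball. By Vitali's lemma there are disjoint critical balls $B(y_i,s_i)$ such that every critical ball $B(y,s)$ meets one with $s\le2s_i$. Note that $\sum s_i^p\le2^p\nu(\mathbf R^n)$.

Suppose $B_v$ meets $B_1$ and $h(v)>\sigma$. Then $B_v\subset B(y,2s)$ for some dense ball $B(y,s)$, and so $B_v\subset B(y_i,7s_i)$ for some $i$. For this $i$ we have $B(y_i,14s_i)\subset B_2$, and the hypothesis gives
$$F_{\mathbf Z}(\Gamma,B(y_i,7s_i))\le\Lambda(7s_i)^p.$$
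By (2.1) these vertices contribute at most $C\Lambda\nu(\mathbf R^n)$ to $\Sigma$.

For the vertices with $h(v)=\sigma$, write $\Gamma=\partial T$ with $T$ an integer chain, and let $T'$ be any integral current. By (2.2) they contribute at most
$$C\,\mathbf M(T-T')+C\sigma\,\mathbf M(\partial T').$$
Let $\sigma\to0$, and then let $T'\to T$ in mass. ∎

## 4. Almost Minimizing Cycles.

Write $\langle t\rangle=\operatorname{dist}(t,\mathbf Z)$, and let $\omega_p$ be the volume of the unit $p$-ball. Fix $c_0\in(0,\frac1{10})$ with $6\omega_pc_0<c_*/2$, and set
$$N(t)=\min\{\langle t\rangle,c_0\}.$$
This function is even, periodic and subadditive.

Let $R$ be a $q$-chain with multiplicity $\theta$. Its **energy measure** and **energy** are
$$\mu_R=N(\theta)\,\mathcal H^q,\qquad E(R)=\mu_R(\mathbf R^n).$$
Its **fractional part** $S_R$ is obtained by subtracting from $\theta$ the nearest integer, where in case of a tie we take the integer closer to 0. Thus $R-S_R$ is an integer chain, and
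$$\mu_R\le\|S_R\|\le c_0^{-1}\mu_R.\tag{4.1}$$
The energy is subadditive, is at most the mass, and vanishes exactly on integer chains.

Since $N$ is subadditive, the area and coarea formulas give the usual mass estimates for images, homotopies and slices with $\mu_R$ in place of $\|R\|$. In particular, 1-Lipschitz maps do not increase energy. Likewise the centers in §2 and Lemma 3.1 may be chosen to control energy instead of mass.

For a $k$-cycle $R$ put
$$\Gamma_R=\partial S_R=-\partial(R-S_R),\qquad\ell(R)=\inf\{\mathbf M(R-Z):\ Z\text{ an integral cycle}\}.$$
If $S$ is any chain such that $R-S$ is an integer chain, then
$$\ell(R)\le\mathbf M(S)+F_{\mathbf Z}(\partial S).\tag{4.2}$$
Indeed, if an integer chain $T$ fills $\partial S$, take $Z=R-S+T$.

Theorem 1.1 extends by approximation to boundaries of integer chains, and $kS_R$ fills $k\Gamma_R$. So for $k$-cycles of any dimension between 1 and $n-1$,
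$$F_{\mathbf Z}(\Gamma_R)+\ell(R)\le C_kE(R).\tag{4.3}$$
From now on $k$-cycles have dimension $p$ unless we say otherwise.

**LEMMA 4.1.** *For every $k$-cycle $R$ there is a $k$-cycle $\tilde R$, supported in $\overline{B_2}$, with $\tilde R=R$ on $B_2$ and $E(\tilde R)\le C\mu_R(B_2)$.*

**Proof.** Take $\tilde R=R-\pi_{a\#}R$, where $\pi_a$ is radial projection in $B_2$ from a suitable center. ∎

**DEFINITION 4.2.** Let $0<\epsilon\le\frac12$. A $k$-cycle $R$ is **$(\epsilon,d)$-minimal** if
$$E(R)\le E(R-D)+\epsilon E(D)$$
for every $k$-cycle $D$ whose support has diameter at most $d$.

Such cycles are produced by the argument of Ekeland's variational principle [E].

**LEMMA 4.3.** *Let $R$ be a $k$-cycle supported in a closed ball $K$, and let $\epsilon,d$ be given. Then there is an $(\epsilon,d)$-minimal $k$-cycle $R'=R-\sum_iD_i$ supported in $K$. The series converges in mass, each $D_i$ is a $k$-cycle with support of diameter at most $d$, and*
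$$\epsilon\sum_iE(D_i)\le E(R)-E(R').\tag{4.4}$$

**Proof.** Call a $k$-cycle $D$ a *move* for $R$ if it is supported in $K$, its support has diameter at most $d$, and
$$E(R-D)+\epsilon E(D)<E(R).$$
Subtract moves $D_1,D_2,\dots$ in succession, stopping if none is left. At each stage choose one whose energy is at least half the supremum over all available moves. Then $\sum E(D_i)\le E(R)/\epsilon$.

By (4.3) we may change $D_i$ by an integral cycle so that $\mathbf M(D_i)\le2C_kE(D_i)$. Retraction onto the convex hull of the original support preserves this bound and restores the support conditions. Hence the series converges in mass, and (4.4) holds.

A move for $R'$ would have positive energy and would be a move at all late stages. This contradicts $E(D_i)\to0$. Finally, if any $D$ violated Definition 4.2 for $R'$, its image under the nearest point retraction onto $K$ would be a move. ∎

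**LEMMA 4.4.** *Let $R$ be an $(\epsilon,10)$-minimal $k$-cycle.*

(a) *$\mu_R(B(x,1))\le C$ for all $x$.*

(b) *If $\mu_R(B_1)>0$, then $\mu_R(B_2)\ge c_k$.*

**Proof.** Take $x=0$ and put $m(t)=\mu_R(B_t)$. For almost every $t\in(1,2)$, the slice $X=\partial(R\llcorner B_t)$ is a $(p-1)$-dimensional $k$-cycle with $E(X)\le m'(t)$. Let $Y$ be any $k$-chain with $\partial Y=X$. Retract $Y$ onto $\overline{B_t}$ and test minimality with $D=R\llcorner B_t-Y$. This gives
$$m(t)\le3E(Y).$$

(a) Use Lemma 3.1 with $h\equiv\sigma\le1$, and take $Y=HX+P(R\llcorner B_t)$. The second term lies in the part of the $p$-skeleton inside $B_3$, and $N\le c_0$. Hence
$$m(t)\le C\sigma m'(t)+C\sigma^{p-n}.$$
If $m(1)$ is large, choose $\sigma$ so that the last term equals $m(t)/2$. We get $m'\ge c\,m^{1+1/(n-p)}$ almost everywhere on $(1,2)$. Integration gives $m(1)^{-1/(n-p)}\ge c$.

(b) By (4.3), $X=X_1+Z$, with $Z$ an integral cycle and $\mathbf M(X_1)\le C_kE(X)$. Fill $Z$ by a cone, which has zero energy. Fill $kX_1$ by the isoperimetric inequality, and divide by $k$. This gives $m(t)\le C_km'(t)^{p/(p-1)}$, which we integrate over $(1,2)$. ∎

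**COROLLARY 4.5.** *There is a least finite constant $L=L(k,\epsilon)\ge0$ such that*
$$F_{\mathbf Z}(\Gamma_R,B(x,r))\le L\,r^{-p}\mu_R(B(x,2r))^2\tag{4.5}$$
*for all $x,r$ and all $(\epsilon,10r)$-minimal $k$-cycles $R$.*

**Proof.** By scaling assume that $B(x,r)=B_1$. If $\mu_R(B_1)=0$, the left side vanishes. Otherwise Lemma 4.1 and (4.3) bound it by $C_k\mu_R(B_2)$, and Lemma 4.4(b) applies. ∎

## 5. The Local Estimate.

**THEOREM 5.1.** *There is $\epsilon=\epsilon(n)>0$ such that $L(k,\epsilon)\le C$ for all $k$.*

We first show that (4.5) improves when $R$ lies close to a plane. Write points as $(x,y)\in\mathbf R^p\times\mathbf R^{n-p}$, and let $\pi(x,y)=(x,0)$.

**LEMMA 5.2.** *Let $R$ be an $(\epsilon,10)$-minimal $k$-cycle. Put $\mu=\mu_R$ and $m=\mu(B_5)$, and suppose that*
$$\int_{B_5}|y|\,d\mu\le\eta m.$$
*If $\delta=\sqrt{\eta+\epsilon}$ is smaller than a dimensional constant, then*
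$$F_{\mathbf Z}(\Gamma_R,B_1)\le C\big(1+\delta L(k,\epsilon)\big)m^2.$$

**Proof.** We may assume $m>0$. By Lemma 4.4(a), $m\le C$.

*Step 1. Little energy is lost under projection.* Let $\Omega=\{|x|<t,\ |y|<t\}$. Choose $t\in(2,3)$ so that $X=\partial(R\llcorner\Omega)$ is a $k$-chain with $\int|y|\,d\mu_X\le2\eta m$. Let $\Delta$ be the ball $\{|x|<t\}$ in $\mathbf R^p$.

Let $J$ be the tangential Jacobian of $\pi$ on $R$. Where $J>0$, let $\theta(x,y)$ be the multiplicity of $R$ with respect to the orientation pulled back by $\pi$. For almost every $x\in\Delta$ the fiber of $R\llcorner\Omega$ over $x$ is finite, and we set
$$u(x)=\sum_y\theta(x,y),\qquad w(x)=\sum_yN(\theta(x,y))\ \ge\ N(u(x)).$$
Then $\pi_\#(R\llcorner\Omega)=u[\Delta]$ and $\int_\Delta w=\int_\Omega J\,d\mu$.

The linear homotopy from $X$ to $\pi_\#X$ has energy at most $2\eta m$. Adding it to $u[\Delta]$ gives a $k$-chain $Y$ in $\overline\Omega$ with $\partial Y=X$. Test minimality with $D=R\llcorner\Omega-Y$. We get $\mu(\Omega)\le\int_\Delta N(u)+C\delta^2m$, that is,
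$$\int_\Omega(1-J)\,d\mu+\int_\Delta\big(w-N(u)\big)\le C\delta^2m.\tag{5.1}$$

We shall use the following consequence of the chain rule in BV. A BV function $f$ with values in $\frac1k\mathbf Z$ has pure jump derivative. So for any 1-periodic Lipschitz function $\psi$,
$$|D(\psi\circ f)|\le C\operatorname{Lip}(\psi)\,\mu_{\partial(f[\Delta])}\qquad\text{on }\Delta.\tag{5.2}$$

Inside $\Delta$ the boundary of $u[\Delta]$ comes only from the part of $X$ where $|y|=t$. This part has energy at most $\eta m$. Apply (5.2) and the Poincaré inequality to $e^{2\pi iu}$. We obtain $\theta_0\in\frac1k\mathbf Z\cap[-\frac12,\frac12]$ with
$$\int_\Delta\langle u-\theta_0\rangle\le C\delta^2m.\tag{5.3}$$
In particular, $N(\theta_0)\le Cm$.

*Step 2. The good fibers.* Let $a=\min\{m,c_0/10\}$, so that $a\ge cm$. Call $x\in\Delta$ *good* if
$$\langle u(x)-\theta_0\rangle\le a\qquad\text{and}\qquad w(x)\le N(u(x))+a.$$
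By (5.1) and (5.3), the remaining points have measure at most $C\delta^2$. For good $x$ we have $w(x)\le Cm$ and $w(x)\le1.1c_0$. Thus one of the following holds.

(A) Every point of the fiber has $\langle\theta\rangle<c_0$. Then $\sum_y\langle\theta\rangle\le1.1c_0$ and $|\theta_0|\le1.2c_0$.

(B) Exactly one point $(x,y(x))$ has $\langle\theta\rangle\ge c_0$. Then the sum of $\langle\theta\rangle$ over the other points is at most $0.1c_0$, and $\langle\theta(x,y(x))-\theta_0\rangle\le0.2c_0$.

If $|\theta_0|\le2c_0$, then $\sum_y\langle\theta\rangle\le3c_0$ on every good fiber. In this case set $G=0$.

Suppose instead that $|\theta_0|>2c_0$. Then $m\ge c$, and (B) holds on every good fiber. We show that $y(x)$ is Lipschitz off a small set, using the BV method of Jerrard and Soner [JS] in the manner of De Lellis and Spadaro [DS].

For each coordinate $y_l$ and each $|s|<t$, let $u_{l,s}(x)$ be the sum of $\theta(x,y)$ over the points of the fiber with $y_l<s$. Inside $\Delta$, the boundary of $u_{l,s}[\Delta]$ has energy at most $\eta m$ plus the energy of the slice of $R\llcorner\Omega$ by $\{y_l=s\}$. The tangential gradient of $y_l$ satisfies
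$$|\nabla y_l|^2\le1-J^2\le2(1-J).$$
By the coarea formula, the Schwarz inequality and (5.1), the integral in $s$ of these boundary energies is at most $C\delta m$.

Put $\psi=(2N/c_0-1)_+$ and
$$f_l(x)=t-\int_{-t}^t\psi(u_{l,s}(x))\,ds.$$
By (5.2), $|Df_l|(\Delta)\le C\delta$. If $x$ is good, then $\langle u_{l,s}(x)\rangle\le0.1c_0$ for $s<y_l(x)$, while $\langle u_{l,s}(x)\rangle\ge1.8c_0$ for $s>y_l(x)$. Hence $f_l(x)=y_l(x)$.

Lipschitz truncation of BV functions [AFP, Theorem 5.34] now gives a map on $\Delta$ which agrees with $(f_l)$ off a set of measure $C\delta$. We may take its Lipschitz constant so small that $J\ge\frac12$ on its graph. Remove the exceptional set from the good points, and let $G$ be the current of integration over the graph.

In both cases the set $\Delta'$ of points which are not good has measure at most $C\delta$. Therefore
$$\int_{\Delta'}w\ \le\ \int_\Delta(w-N(u))+\int_\Delta\langle u-\theta_0\rangle+N(\theta_0)|\Delta'|\ \le\ C\delta m.\tag{5.4}$$
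Moreover, on each good fiber in $\Omega$, the multiplicities of $R-\theta_0G$ have total distance at most $3c_0$ from $\mathbf Z$.

*Step 3. Application of the Stopping Lemma.* Let $S''$ be the fractional part of $R-\theta_0G$, and put
$$S'=\theta_0G+S'',\qquad\Gamma'=\partial S'.$$
On $B_2$ we have $\Gamma'=\partial S''$. The difference $S'-S_R$ is an integer chain carried by the graph, with multiplicity at most one. So $\Gamma'\in\mathcal B$. Since $m\ge c$ whenever $G\ne0$, every ball $B$ of radius $r$ satisfies
$$|F_{\mathbf Z}(\Gamma',B)-F_{\mathbf Z}(\Gamma_R,B)|\le Cm^2r^p.\tag{5.5}$$

Let $\nu_0$ be the restriction of $\mu$ to the points of $\Omega$ where $J<\frac12$ or $x\in\Delta'$. Let $\nu_1$ be the part of $\|G\|$ lying over $\Delta'$. Set $\nu=A(\nu_0/m+\nu_1)$, where $A\ge1$ is a dimensional constant to be chosen. By (5.1) and (5.4), $\nu(\mathbf R^n)\le CA\delta$.

Suppose that $B(z,2r)\subset B_2$ and $\nu(B(z,2r))\le r^p$. Integration over the good fibers gives
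$$\mu(B(z,2r))\le\nu_0(B(z,2r))+Cmr^p\le Cmr^p,$$
$$\|S''\|(B(z,r))\le(c_0^{-1}\nu_0+\nu_1)(B(z,r))+6c_0\omega_pr^p.$$
For $A$ large the last quantity is less than $c_*r^p$, and so $B(z,r)$ is light for $\Gamma'$. The first inequality, together with (4.5) and (5.5), gives
$$F_{\mathbf Z}(\Gamma',B(z,r))\le C(1+L)m^2r^p.$$
For small $\delta$ the Stopping Lemma now yields $F_{\mathbf Z}(\Gamma',B_1)\le C\delta(1+L)m^2$. One more use of (5.5) completes the proof. ∎

We need two facts about a stationary $p$-varifold $V$, both due to Allard [A, §5]. First, the ratios $r^{-p}\|V\|(B(z,r))$ are nondecreasing in $r$. Second, the restriction of $V$ to the points of positive density is rectifiable. Thus at $\|V\|$-almost every point, either the density is zero or $\|V\|$ has an approximate tangent plane with positive multiplicity.

**Proof of Theorem 5.1.** Suppose the theorem fails. Then there are $\epsilon_j\to0$ and $k_j$ with $L_j=L(k_j,\epsilon_j)\to\infty$. Each $L_j$ is finite, so there are $(\epsilon_j,10)$-minimal $k_j$-cycles $R_j$ with
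$$F_{\mathbf Z}(\Gamma_j,B_1)>\tfrac12L_jm_j^2.\tag{5.6}$$
Here $\Gamma_j=\Gamma_{R_j}$, $\mu_j=\mu_{R_j}$ and $m_j=\mu_j(B_2)>0$.

Let $V_j$ be the rectifiable varifold in $B_2$ with weight $\mu_j/m_j$. Pass to a subsequence converging to a varifold $V$. Let $f$ be a diffeomorphism equal to the identity outside a compact subset of $B_2$. Testing minimality with $D=R_j-f_\#R_j$ gives
$$\int(Jf-1)\,dV_j\ge-C_f\,\epsilon_j.$$
Hence $\int(Jf-1)\,dV\ge0$ for all such $f$, and $V$ is stationary. By monotonicity,
$$\|V\|(\overline B(z,r))\le Cr^p\qquad\text{for }z\in B_{3/2},\ r\le\tfrac14.\tag{5.7}$$

Fix a small $\eta>0$. For small $\rho$ take $h\equiv2\rho$, and consider the vertices $v$ for which $B_v=B(v,\rho)$ meets $B_1$. Call $v$ *flat* if there are a point $z\in\overline B(v,2\rho)$ and a $p$-plane $\Pi$ through $z$ with
$$\int_{\overline B(z,15\rho)}\operatorname{dist}(\cdot,\Pi)\,d\|V\|<3\rho\,\eta\,\|V\|(B(z,15\rho)).$$
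For flat $v$ and large $j$, Lemma 5.2 applies after rescaling to the ball $B(z,3\rho)\supset B_v$. The balls $\overline B(v,17\rho)$ have bounded overlap. So by (5.7), for large $j$,
$$\sum_{v\text{ flat}}F_{\mathbf Z}(\Gamma_j,B_v)\le C(1+\sqrt\eta\,L_j)\sum_v\rho^{-p}\mu_j(B(v,17\rho))^2\le C(1+\sqrt\eta\,L_j)m_j^2.\tag{5.8}$$

For the other vertices, (4.5) gives, as $j\to\infty$,
$$\sum_{v\text{ not flat}}F_{\mathbf Z}(\Gamma_j,B_v)\le(q(\rho)+o(1))L_jm_j^2,\tag{5.9}$$
where
$$q(\rho)=\sum_{v\text{ not flat}}\rho^{-p}\|V\|(\overline B(v,2\rho))^2.$$

We claim that $q(\rho)\to0$ as $\rho\to0$. Write $q(\rho)=\int q_\rho\,d\|V\|$, where $q_\rho(z)$ is the sum of $\rho^{-p}\|V\|(\overline B(v,2\rho))$ over the non-flat $v$ with $|v-z|\le2\rho$. By (5.7), $q_\rho\le C$. If the density at $z$ is zero, then $q_\rho(z)\to0$. If $\|V\|$ has a tangent plane of positive multiplicity at $z$, then for small $\rho$ every $v$ with $|v-z|\le2\rho$ is flat, so $q_\rho(z)=0$. The claim follows by dominated convergence.

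It remains to glue. If all the $B_v$ are light for $\Gamma_j$, use Theorem 3.4(a). If one is not, then $m_j\ge c\rho^p$ by (4.1). In that case apply Theorem 3.4(b) to the fractional part of the cycle $\tilde R_j$ of Lemma 4.1, whose boundary equals $\Gamma_j$ on $B_2$. The additional term is at most $Cm_j/\rho\le C\rho^{-p-1}m_j^2$.

In either case, (5.6), (5.8) and (5.9) give
$$\tfrac12L_j\le C\rho^{-p-1}+C\big(\sqrt\eta+q(\rho)+o(1)\big)L_j,$$
with $C$ independent of $\eta$ and $\rho$. Choose $\eta$, and then $\rho$, so that $C(\sqrt\eta+q(\rho))<\frac14$. This contradicts $L_j\to\infty$. ∎

## 6. Integral Boundary Duality.

We now prove the main result, for all $\Gamma\in\mathcal B$.

**THEOREM 6.1.** $F_{\mathbf Z}(\Gamma)\le C_nF_{\mathbf R}(\Gamma)$.

Fix the $\epsilon$ of Theorem 5.1. Say that a $k$-cycle $R$ is **tame at scale $r$** if
$$\|S_R\|(B)+F_{\mathbf Z}(\Gamma_R,B)\le\Lambda_0\rho^p$$
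for every ball $B$ of radius $\rho\le r$. We choose the dimensional constant $\Lambda_0$ so that both of the following hold.

(1) *Every $(\epsilon,10r)$-minimal $k$-cycle is tame at scale $r$.* This follows from Lemma 4.4(a) and Theorem 5.1.

(2) *Every $k$-cycle which is simplicial for the mesh $h\equiv r$ is tame at scale $r$.* Indeed, the coefficients of $S_R$ and $\Gamma_R$ are then bounded by $C$, and (2.2) applies.

**PROPOSITION 6.2.** *Let $R$ be a $k$-cycle in a closed ball $K$ which is tame at scale $r$. Then there is an $(\epsilon,20r)$-minimal $k$-cycle $R'$ in $K$ with*
$$\ell(R-R')\le C\big(E(R)-E(R')\big).$$

**Proof.** Take $R'=R-\sum D_i$ from Lemma 4.3. Put $S=\sum_iS_{D_i}$ and $\Gamma=\partial S$. Then $R-R'-S$ is an integer chain, so $\Gamma\in\mathcal B$. By (4.1) and (4.4),
$$\mathbf M(S)\le\sum_i\mathbf M(S_{D_i})\le C\big(E(R)-E(R')\big).\tag{6.1}$$
Both $R$ and $R'$ are tame at scale $r$, and $S-S_R+S_{R'}$ is an integer chain. Hence every ball $B$ of radius $\rho\le r$ satisfies
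$$F_{\mathbf Z}(\Gamma,B)\le C\rho^p+\|S\|(B).\tag{6.2}$$

We claim that for all $x$,
$$F_{\mathbf Z}(\Gamma,B(x,r))\le C\|S\|(B(x,2r)).\tag{6.3}$$
Let $\nu=2c_*^{-1}\|S\|\llcorner B(x,2r)$. If $\nu(\mathbf R^n)>(r/100)^p$, then (6.3) follows from (6.2). Otherwise we use the Stopping Lemma, rescaled to $B(x,r)$. Suppose $B(z,2\rho)\subset B(x,2r)$ and $\nu(B(z,2\rho))\le\rho^p$. Then $S$ shows that $B(z,\rho)$ is light, and (6.2) gives the remaining hypothesis with $\Lambda=C$. This proves (6.3).

Apply Theorem 3.4(b), with $U=\mathbf R^n$ and $d=20r$, to the partial sums of $\Gamma=\sum\Gamma_{D_i}$. By (4.3) the tails tend to zero in $F_{\mathbf Z}$. So by (2.1) we may pass to the limit, and (6.3) gives
$$F_{\mathbf Z}(\Gamma)\le C\sum_v\|S\|(B(v,2r))+C\sum_i\mathbf M(S_{D_i}).$$
The balls $B(v,2r)$ have bounded overlap. Now use (6.1) and (4.2). ∎

**COROLLARY 6.3.** *If a $k$-cycle $R$ is tame at some scale, then $\ell(R)\le CE(R)$.*

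**Proof.** The cycle $R'$ of Proposition 6.2 is tame at scale $2r$, so the construction can be repeated. We obtain $R=R_0,R_1,R_2,\dots$ in a fixed ball $K$, with $R_j$ being $(\epsilon,10\cdot2^jr)$-minimal for $j\ge1$.

For large $j$ we may take $D=R_j$ in Definition 4.2. This gives $E(R_j)=0$, so $R_j$ is an integral cycle. Since $\ell$ is subadditive,
$$\ell(R)\le\sum_{i<j}\ell(R_i-R_{i+1})\le C\sum_{i<j}\big(E(R_i)-E(R_{i+1})\big)=CE(R).\qquad∎$$

**Proof of Theorem 6.1.** By approximation we may assume that $\Gamma$ is a nonzero integral cycle. Put $\lambda=F_{\mathbf R}(\Gamma)$. The Duality Lemma provides a real current $S$ with $\partial S=\Gamma$ and $\mathbf M(S)\le\lambda$. After retraction onto a closed ball containing $\operatorname{supp}\Gamma$, it has compact support.

Apply Lemmas 3.1 and 3.2 with $h\equiv\sigma$, assigning $\{S\}$ and $\{\Gamma\}$ to every vertex. We get
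$$\Gamma=\partial(H\Gamma+T_0)+\Gamma^\flat,\qquad\mathbf M(H\Gamma+T_0)\le C\sigma\mathbf M(\Gamma)+C\lambda.$$
The cycle $\Gamma^\flat$ bounds an integer simplicial chain $T^\flat$. It also bounds the real simplicial chain $PS-T_0$, of mass at most $C\lambda$.

On a finite subcomplex, the equation $\partial S^\flat=\Gamma^\flat$ is a linear system with integer coefficients. Its rational solutions are dense among the real ones. So for some $k$ it has a solution $S^\flat$ which is a simplicial $k$-chain of mass at most $C\lambda$.

The $k$-cycle $R=S^\flat-T^\flat$ is tame at scale $\sigma$, and $E(R)\le\mathbf M(S^\flat)\le C\lambda$. By Corollary 6.3 there is an integral cycle $Z$ with $\mathbf M(R-Z)\le C\lambda$. Then
$$T^\flat+Z=S^\flat-(R-Z)$$
is an integral filling of $\Gamma^\flat$ of mass at most $C\lambda$. Hence $F_{\mathbf Z}(\Gamma)\le C\lambda+C\sigma\mathbf M(\Gamma)$, and we let $\sigma\to0$. ∎

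For an integral cycle the infimum $F_{\mathbf Z}(\Gamma)$ is attained [FF]. This gives the form of the theorem stated in the Introduction.

## 7. Applications.

**COROLLARY 7.1.** *For every integral boundary $\Gamma$ in $\mathbf R^n$ and every $k\ge1$,*
$$C_n^{-1}\,k\,F_{\mathbf Z}(\Gamma)\ \le\ F_{\mathbf Z}(k\Gamma)\ \le\ k\,F_{\mathbf Z}(\Gamma).$$

**Proof.** We have $F_{\mathbf Z}(k\Gamma)\ge F_{\mathbf R}(k\Gamma)=kF_{\mathbf R}(\Gamma)$. Apply Theorem 6.1. ∎

The examples of [Y], [M] and [W] show that a mass-minimizing integral current need not be calibrated. Nevertheless, some calibration always detects a fixed fraction of its mass.

**COROLLARY 7.2.** *If $T$ is a mass-minimizing integral current in $\mathbf R^n$, there is a smooth exact form $\phi$ of comass at most one with $T(\phi)\ge\mathbf M(T)/2C_n$.*

**Proof.** We have $F_{\mathbf R}(\partial T)\ge\mathbf M(T)/C_n$. Take $\phi=d\alpha$ with $\alpha$ nearly optimal in Definition 2.1. ∎

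The next statement was proved in [Yo] with a constant depending on $k$.

**COROLLARY 7.3.** *Let $Y$ be an integral $p$-cycle in $\mathbf R^n$ with multiplicity $\theta$, where $p\ge1$. For every $k$ there is an integral cycle $Z$ with*
$$\mathbf M(Y-kZ)\le(2+C_n)\int\operatorname{dist}(\theta,k\mathbf Z)\,d\mathcal H^p.$$

**Proof.** Put $R=Y/k$. The integral equals $k\,\mathbf M(S_R)$. If it vanishes, take $Z=R$. Otherwise use (4.2) and Theorem 6.1, which give $\ell(R)\le(1+C_n)\mathbf M(S_R)$. ∎

Finally, an integral current $T$ has two flat norms. They are the infima of $\mathbf M(A)+\mathbf M(B)$ over the decompositions $T=A+\partial B$ with $A,B$ real, and with $A,B$ integral.

**COROLLARY 7.4.** *The integral flat norm of an integral current in $\mathbf R^n$ is at most $C$ times its real flat norm.*

**Proof.** Let $T=A+\partial B$ be a real decomposition, and put $\lambda=\mathbf M(A)+\mathbf M(B)$. Since $\partial T=\partial A$, Theorem 6.1 gives an integral current $A'$ with $\partial A'=\partial T$ and $\mathbf M(A')\le C\lambda$. (In dimension zero take $A'=0$.) Then $Z=T-A'$ is an integral cycle. In $\mathbf R\times\mathbf R^n$,
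$$([1]-[0])\times Z=\partial\big\{[0,1]\times(A-A')+([1]-[0])\times B\big\}.$$
By Theorem 6.1 this cycle bounds an integral current $W$ of mass at most $C\lambda$.

Choose $s\in(0,1)$ so that the slice of $W$ at height $s$ is integral and has mass at most $C\lambda$. Project this slice, and the part of $W$ above it, to $\mathbf R^n$. This writes $Z=A''+\partial B''$ with $A''$ and $B''$ integral and of mass at most $C\lambda$. ∎

**REMARK 7.5.** The proof of Theorem 5.1 is by compactness, and so it gives no numerical value for $C_n$. The best constant is left undetermined, even for curves in $\mathbf R^4$.
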